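\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\z}{\zeta}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\uu}{\underline u}
\newcommand{\ee}{\mathbf e}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\Op}{\mathcal S}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Long water waves]{Almost global existence of long gravity water waves in finite depth}
\author{Claude}
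\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional gravity water waves of finite depth on the real line. We prove that smooth waves of wavelength $\mu^{-1}$ and amplitude at most $\mu^{\frac12+\kappa}$, $\kappa>0$, remain smooth for times of order $\mu^{-N}$, for every $N$. This covers all smooth data in the Korteweg-de Vries (KdV) regime, where the known lifespan is of order $\mu^{-3}$. No spatial decay beyond $L^2$ is assumed, and solitary waves are allowed. Treating the system as a perturbation of KdV, we construct frequency-localized almost conservation laws and show that almost no energy crosses a band of intermediate frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the gravity water wave system over a flat bottom:
\begin{equation}\label{WW}
\begin{cases}
\dt\eta=G(\eta)\psi,\\[1mm]
\dt\psi=-\eta-\dfrac12\psi_x^2+\dfrac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
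\end{cases}
\qquad (t,x)\in\R\times\R .
\end{equation}
Gravity and depth are normalized to $1$. The fluid occupies $\{-1<y<\eta(t,x)\}$, $\psi$ is the trace of the velocity potential on the surface, and $G(\eta)$ is the Dirichlet-Neumann operator with a Neumann condition on the bottom. We use the unknown $U=(\eta,v)$, where $v=\psi_x$. A \emph{long wave} is a solution with initial data
\begin{equation}\label{long}
U_0(x)=\delta\,\mathbf U(\mu x),\qquad 0<\delta,\mu\ll1 .
\end{equation}
The case $\delta=\mu^2$ is the KdV regime, which contains the small solitary waves and their collisions. See \cite{La13} for background.

Long waves are known to exist for times of order $(\delta\mu)^{-1}$. In the KdV regime they are described on this time scale by two KdV equations; see \cite{Cr,SW,BCL,AL}. Harrop-Griffiths, Ifrim, and Tataru \cite{HIT} proved that data of size $\eps$ in a Sobolev space have lifespan at least of order $\eps^{-2}$, which for \eqref{long} is $\mu\delta^{-2}$. In the KdV regime both results stop at $\mu^{-3}$, which is one unit of time for the KdV equation. See \cite{FM} for a recent account, \cite{Ba,GP} for higher order normal forms and the question of longer times, and \cite{PSTT,HJ} for model equations.

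In infinite depth, small localized solutions exist almost globally \cite{Wu} and in fact globally \cite{IP,AD}. Global existence also holds in finite depth for a three-dimensional fluid \cite{Wa}. These results rest on dispersive decay. For \eqref{WW} decay fails, since there are arbitrarily small solitary waves.

The purpose of this paper is to show that long waves nevertheless exist beyond every polynomial time scale. Let $P_{>\ld}$ be the projection onto the frequencies $|\xi|>\ld$.

\begin{theorem}\label{THM}
There is an integer $s$ for which the following statements hold.

\smallskip\noindent
{\rm(i) (data with a small tail).} Given an integer $N\ge1$ and $\Lambda>0$, there are $\ld_0,\eps_0>0$ with the following property. If $0<\eps\le\eps_0$ and $U_0\in H^\infty(\R)$ satisfies
\begin{equation}\label{data}
\|U_0\|_{L^2}\le\eps,\qquad \|P_{>\ld_0}U_0\|_{H^{s+3}}\le\eps^{3N+5},
\end{equation}
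then the solution to \eqref{WW} exists and is smooth for $|t|\le\eps^{-N}$. On this interval
\[
\|U(t)\|_{H^s}\le C\eps,\qquad \|P_{>\Lambda}U(t)\|_{H^s}\le\eps^{3N+4},
\]
where $C$ is an absolute constant.

\smallskip\noindent
{\rm(ii) (long waves).} Given $N\ge1$ and $\kappa>0$, there is an integer $n$ with the following property. For every $R>0$ there is $\mu_0>0$ such that, if
\[
\mathbf U\in H^\infty(\R),\qquad\|\mathbf U\|_{H^n}\le R,\qquad 0<\mu\le\mu_0,\qquad 0<\delta\le\mu^{\frac12+\kappa},
\]
then the solution with data \eqref{long} exists and is smooth for $|t|\le\mu^{-N}$, and $\|U(t)\|_{H^s}\le CR\mu^\kappa$.
\end{theorem}

The KdV regime corresponds to $\kappa=\frac32$, with no restriction on the size or direction of the profile. Part (ii) also covers $\mu^2\ll\delta\le\mu^{\frac12+\kappa}$. In that range the shallow water equations form shocks at times of order $(\delta\mu)^{-1}$, whereas the water wave keeps a small slope almost globally.

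Our comparison with an integrable equation is in the spirit of the work of Chapouto, Forlano, Li, Oh, and Pilod \cite{CFLOP} on the intermediate long wave equation. They treat that finite depth model as a smoothing perturbation of the integrable Benjamin-Ono equation, and estimate the change of a family of Benjamin-Ono conservation laws indexed by a frequency scale. We take a loosely similar view of \eqref{WW} at the low end of the spectrum.

At small frequencies, \eqref{WW} is a perturbation of two KdV equations, and KdV has a local conservation law at every frequency scale \cite{KV}. We construct approximate laws of this kind for \eqref{WW}. A Gronwall argument, as in \cite{CFLOP}, cannot reach our time scale. Instead, we bound the defects by space-time norms, which we control by pairing the same laws in interaction Morawetz identities. One of these identities needs a sign condition, which \eqref{WW} inherits from KdV (Lemma \ref{LEM:sign}).

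No decay is proved for the lowest frequencies, where the solitary waves are. They enter only through the exact conservation of momentum and the fact that they travel faster than all other waves. We start from trivial bounds, which lose the full factor $\eps^{-N}$, and we gain $\eps^{1/2}$ each time the frequency threshold is multiplied by a fixed constant. After finitely many steps, the part of the solution above the threshold is so small that it evolves essentially linearly. We estimate that part by a weighted energy, using that the bottom has only a smoothing effect at high frequencies (Lemma \ref{LEM:K}).

\begin{remark}
Corrected density-flux identities, and their use to obtain bilinear $L^2$ and $L^6$ bounds under a defocusing condition, are due to Ifrim and Tataru \cite{IT1,IT4}, who treat cubic dispersive equations; see also \cite{PV}. Section \ref{SEC:mid} relies on their method. What we add is the treatment of quadratic terms in the presence of a non-decaying low frequency part, and the iteration in the threshold. Momentum densities were used for local energy decay of water waves in \cite{AIT}. The weight in Section \ref{SEC:high} is a solution-dependent version of Alinhac's ghost weight \cite{Al}. The sign in Lemma \ref{LEM:sign} is the modulational stability of long Stokes waves, found by Benjamin \cite{Be} and Whitham \cite{Wh}.
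\end{remark}

\begin{remark}
We do not prove global existence, nor almost global existence for all small data. The sign just mentioned changes at $|\xi|\approx1.363$, so our argument needs the second condition in \eqref{data}. We also make no claim that the KdV approximation stays accurate on these times. The proof does not apply on the circle.
\end{remark}

\section{Notations}\label{SEC:not}

Implicit constants in $\les$ and $O(\cdot)$ may depend on $N$ and on fixed thresholds and cutoffs. They never depend on $\eps$, the time interval, or the solution. The parameter $\eps$ is taken small last.

We write $f(x)=\int e^{ix\xi}\hat f(\xi)d\xi$, $D=-i\dx$, and $\jb\xi=1+|\xi|$. The norm $|f|_r=\int\jb\xi^r|\hat f|d\xi$, $r\ge0$, is an algebra norm controlled by the $H^{r+1}$-norm. Fix a smooth even $\chi$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\nu\in2^{\mathbb Z}$, put $\phi_\nu(\xi)=\chi(\xi/\nu)-\chi(2\xi/\nu)$.

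Let
\[
c(\xi)=\sqrt{\tanh\xi/\xi},\qquad\omega(\xi)=\xi c(\xi)=\xi-\tfrac16\xi^3+O(\xi^5).
\]
On $(0,\infty)$ we have $\omega'>0$ and $\omega''<0$, since $\omega$ is the geometric mean of $\xi$ and $\tanh\xi$. In particular,
\begin{equation}\label{speed}
1-\omega'(\xi)\ge c_0\min(\xi^2,1)
\end{equation}
with an absolute constant $c_0>0$.

A \emph{label} is a pair $\z=(\s,\xi)\in\{\pm\}\times\R$. We put $-\z=(\s,-\xi)$, $\omega(\z)=\s\omega(\xi)$, and $g(\z)=\s\omega'(\xi)$. For a pair of real functions $q=(q_+,q_-)$, let $\hat q(\z)=\hat q_\s(\xi)$. Given labels $\z_1,\dots,\z_j$, let
\[
\Sigma=\xi_1+\dots+\xi_j,\qquad\Omega=\omega(\z_1)+\dots+\omega(\z_j),\qquad\Gamma_j=\{\Sigma=0\}.
\]
A \emph{polynomial} in $q$ is a finite sum of terms
\[
\rho_j(q)(x)=\int e^{ix\Sigma}\rho_j(\z_1,\dots,\z_j)\,\hat q(\z_1)\cdots\hat q(\z_j)\,d\z_1\cdots d\z_j
\]
with smooth symmetric symbols independent of $\eps$; the integral includes the sum over signs. A symbol is even or odd according to its behavior when every $\z_i$ is replaced by $-\z_i$. If $q$ has bounded spectrum, we may cut off the symbol. By Fourier inversion, $\rho_j(q)$ is then an integral of products of translates of $q$ against a Schwartz kernel. We use this representation throughout.

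For example, let
\[
W(\xi_1,\xi_2)=\frac{\omega(\xi_1)+\omega(\xi_2)}{\xi_1+\xi_2}=1+O(\xi_1^2+\xi_2^2),
\]
which is smooth. If $f$ has spectrum in $[-\ld,\ld]$ with $\ld\le1$, then scaling gives
\begin{equation}\label{W}
W(f,f)=f^2+\int k(y)f(\cdot+y_1)f(\cdot+y_2)\,dy,\qquad\|k\|_{L^1}\le C_0\ld^2,
\end{equation}
with $k$ Schwartz and $C_0$ absolute.

Write $G(\eta)=-\dx K(\eta)\dx$, where $K(\eta)v=\int_{-1}^\eta\Phi_x\,dy$ and $\Phi$ is the velocity potential. We need the following form of the classical fact that $G(\eta)-G(0)$ is smoothing.

\begin{lemma}\label{LEM:K}
If $|\eta|_4$ is small, then $K(\eta)=c(D)^2+\sum_{j\ge1}K_j(\eta)$, where $K_j$ is $j$-linear in $\eta$ and has a smooth, real, even symbol satisfying
\[
|k_j(\theta_1,\dots,\theta_j;\xi)|\le C^j\jb\xi^{-3}\prod_i\jb{\theta_i}^4 .
\]
Here $\theta_i$ are the frequencies of $\eta$ and $\xi$ is that of $v$. For bounded $\theta$, all derivatives of $k_j$ decay rapidly in $\xi$.
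\end{lemma}

\begin{proof}
The change of variables $y=-1+z(1+\eta)$ turns $\jb{K(\eta)v,v}=\iint|\nabla\Phi|^2$ into $\iint(I+A)\nabla\Phi\cdot\nabla\Phi$ on $\R\times(0,1)$, where
\[
I+A=\begin{pmatrix}1+\eta&-z\eta_x\\-z\eta_x&(1+z^2\eta_x^2)/(1+\eta)\end{pmatrix}.
\]
Let $E$ be the multiplier $(\cosh z\xi,-i\sinh z\xi)/\cosh\xi$, and let $\Pi$ be the orthogonal projection onto gradients of functions vanishing at $z=1$. Then $E^*E=c(D)^2$ and $\Pi E=0$. The variational equation reads $(I+\Pi A)\nabla\Phi=Ev$, so
\[
K(\eta)=c(D)^2+E^*A(I+\Pi A)^{-1}E.
\]
Both $E$ and $\Pi$ are smooth operator-valued multipliers of norm at most $1$. The Neumann series therefore gives smooth symbols with $|k_j|\le C^j\prod\jb{\theta_i}$. They are real and even because $K$ is real and covariant under $x\mapsto-x$. This proves the stated bound when $|\xi|\le\max(j^2,2\sum|\theta_i|)$.

For the remaining $\xi$, which we may take positive, we use the Craig-Sulem recursion \cite{CS}. Let $t_l=1$ for even $l$ and $t_l=\tanh$ for odd $l$. Testing $K$ on superpositions of the potentials $e^{ix\xi}\cosh(\xi(1+y))/\cosh\xi$ gives
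\[
(K(\eta)D-1)\sum_{l\ge0}\frac{\eta^l}{l!}D^lt_l(D)=\sum_{l\ge0}\frac{\eta^l}{l!}D^l(t_{l+1}-t_l)(D).
\]
This determines $\xi k_j$ recursively. All intermediate frequencies lie in $[\xi/2,2\xi]$, where $|t_{l+1}-t_l|\le2e^{-\xi}$. Since $\frac14+(e^{1/4}-1)<1$, induction gives $|\xi k_j|\le2e^{-\xi}(8\xi)^j$. This is at most $Ce^{-\xi/2}$, because $j\le\sqrt\xi$. Finally, every term produced by the recursion contains a factor $t_{l+1}-t_l$, which gives the decay of the derivatives.
\end{proof}

It follows that \eqref{WW} has the form $\dt U=X(U)$, where $X$ is a power series whose $j$-linear symbols are smooth and bounded by $C^j\prod\jb{\xi_i}^p$. Here and below $p$ denotes an absolute constant, which may be increased finitely many times. We fix $s\ge2p+2$.

In the variables $u_\s=\frac12(\eta+\s c(D)v)$, the system reads
\begin{equation}\label{diag}
\dt u_\s+i\s\omega(D)u_\s=\dx\sum_{j\ge2}\mathcal N_{j,\s}(u).
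\end{equation}
The symbols $n_{j,\s}$ are smooth, real, and even. At zero frequency, $\mathcal N_{2,\s}$ reduces to the shallow water term $-\frac12(\eta v+\frac\s2v^2)$. Hence
\begin{equation}\label{n0}
n_{2,\s}\big((\s,0),(\s,0)\big)=-\tfrac34\s,
\end{equation}
which is the coefficient in the KdV equation $u_t+\s(u+\frac16u_{xx}+\frac34u^2)_x=0$.

The energy $\frac12\int\eta^2+vK(\eta)v\,dx$ is conserved, and so is the momentum
\begin{equation}\label{mom}
\int\eta v\,dx=\int\mathcal P(u)\,dx,\qquad\mathcal P(u)=\sum_\s\s\big(c(D)^{-1/2}u_\s\big)^2 .
\end{equation}
Thus the symbol of each homogeneous term of $\dt\mathcal P(u)$ vanishes on $\Gamma_j$.

\begin{lemma}\label{LEM:trunc}
Let $m\ge2$ be an integer. Suppose that $\|U\|_{H^s}\les\eps$ and $\|P_{>\ld}U\|_{H^s}\les\eps^m$. Then $\uu=P_{\le m\ld}u$ satisfies \eqref{diag}, with the sum restricted to $j\le m$, up to an error with bounded spectrum and $L^2$-norm $O(\eps^m)$.
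\end{lemma}

\begin{proof}
In the nonlinearity, we may drop the terms with $j>m$ and replace either $u$ or $\uu$ by $P_{\le\ld}u$, at a cost $O(\eps^m)$. The resulting terms are unchanged by $P_{\le m\ld}$.
\end{proof}

\section{Almost global a priori bound}\label{SEC:main}

In this section we reduce Theorem \ref{THM} to two propositions.

\subsection{The bootstrap hypothesis}

We use the following consequence of the local theory; see \cite[Chapter 4]{La13} and \cite[Theorem 1]{HIT}. If $s$ is large and $U_0\in H^\infty$ is small in $H^s$, then there is a unique local solution, continuous in $H^\infty$, and it can be continued as long as it stays small in $H^s$.

The velocity at the surface and the Taylor coefficient are
\[
B=\frac{G(\eta)\psi+\eta_xv}{1+\eta_x^2},\qquad V=v-B\eta_x,\qquad a=1+B_t+VB_x.
\]
As usual \cite{La05,ABZ}, high frequencies are measured through a good unknown. For $h=(h_1,h_2)$, put
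\[
(\CC h)_\s=\sqrt a\,h_1+\s c(D)\big(h_2-\dx(Bh_1)\big).
\]
For dyadic $\nu$ and $\ld$, let
\[
z^\nu=\CC\phi_\nu(D)U,\qquad Y_\ld=\sup_{\nu\ge\ld}\jb\nu^{s+2}\|z^\nu\|_{L^2}.
\]
If $U$ is small in $H^s$, then $\|h\|_{H^{-1}}\les\|\CC h\|_{L^2}\les\|h\|_{H^1}$. Hence
\begin{equation}\label{Y}
\|P_{>\ld}U\|_{H^s}\les Y_\ld\les\|P_{>\ld/2}U\|_{H^{s+3}}.
\end{equation}

Set $M=3N+4$. Decreasing $\Lambda$, we assume that it is dyadic and that $2M\Lambda<\xi_*$, where $\xi_*\in(0,1)$ is the absolute constant of Lemma \ref{LEM:sign}. Our bootstrap hypothesis is
\begin{equation}\label{boot}
\|U(t)\|_{H^s}\le C_*\eps,\qquad Y_\Lambda(t)\le\eps^M\qquad\text{for }0\le t\le T,
\end{equation}
where $T\le\eps^{-N}$ and $C_*$ is a large absolute constant. All space-time norms are taken over $[0,T]\times\R$.

\begin{proposition}\label{PROP:mid}
For every $\ld_*\in(0,\Lambda]$ there is $\ld_0\in(0,\ld_*]$ such that \eqref{data} and \eqref{boot} imply
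\begin{equation}\label{mid}
\sup_{0\le t\le T}\|P_{>\ld_*}U(t)\|_{H^s}\les\eps^{N+2}.
\end{equation}
\end{proposition}

\begin{proposition}\label{PROP:high}
There is a dyadic $\ld_*=\ld_*(N,\Lambda)\le\Lambda$ such that \eqref{data} with $\ld_0\le\ld_*$, \eqref{boot}, and \eqref{mid} imply $Y_\Lambda\les\eps^{M+1}$ on $[0,T]$.
\end{proposition}

\subsection{Proof of Theorem \ref{THM}}

We take the two propositions for granted here and prove them in Sections \ref{SEC:mid} and \ref{SEC:high}.

Choose $\ld_*$ by Proposition \ref{PROP:high}, and then $\ld_0$ by Proposition \ref{PROP:mid}; we may assume $\ld_0\le\Lambda/2$. By \eqref{data} and \eqref{Y}, the inequalities \eqref{boot} hold strictly at $t=0$. Suppose that they hold on $[0,T]$. The propositions give $Y_\Lambda\les\eps^{M+1}$. Conservation of energy and Lemma \ref{LEM:K} give $\|u(t)\|_{L^2}^2\le C\eps^2+O(\eps^3)$, with $C$ independent of $C_*$. Together with \eqref{Y}, this yields $\|U(t)\|_{H^s}\le\frac12C_*\eps$ if $C_*$ is large and $\eps$ is small.

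Both inequalities in \eqref{boot} have improved. By continuity and the local theory, they hold up to $T=\eps^{-N}$, and then $\|P_{>\Lambda}U\|_{H^s}\les\eps^{M+1}$. Negative times follow from the symmetry $(\eta,v,t)\mapsto(\eta,-v,-t)$. This proves (i).

For (ii), apply (i) with $\eps=R\mu^\kappa$ and an integer $N'>N/\kappa$. We have $\|U_0\|_{L^2}\le\eps$, and $\|P_{>\ld_0}U_0\|_{H^{s+3}}\les R\mu^n$ if $n\ge s+3$. So \eqref{data} holds for small $\mu$ once $n>\kappa(3N'+5)$. \qed

\section{Intermediate frequencies}\label{SEC:mid}

In this section we prove Proposition \ref{PROP:mid}. The constant $\ld_0$ is specified at the end.

\subsection{The KdV structure}

By Lemma \ref{LEM:trunc}, $\uu=P_{\le M\Lambda}u$ solves a polynomial equation of degree $M$, up to $O(\eps^M)$.

For $\xi,\xi'>0$ we have $\max(\omega(\xi),\omega(\xi'))<\omega(\xi+\xi')<\omega(\xi)+\omega(\xi')$. Hence, away from the origin and up to permutations, the zeros of $\Omega$ on $\Gamma_3$ are the points
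\begin{equation}\label{res3}
\big(\z,-\z,(\s',0)\big).
\end{equation}
These zeros are simple, because $|g(\z)|<1$. Let $\vartheta(\xi)=1-\chi(\xi/\ld_0)$. Then the symbol
\[
b_\s(\z_1,\z_2)=\vartheta(\xi_1)\vartheta(\xi_2)\,\frac{(\xi_1+\xi_2)\,n_{2,\s}(\z_1,\z_2)}{\omega(\z_1)+\omega(\z_2)-\s\omega(\xi_1+\xi_2)}
\]
is smooth, real, and even. With $\mathcal B$ the corresponding bilinear map, we make the partial normal form transformation
\[
q=\uu+\mathcal B(\uu,\uu).
\]
The spectrum of $q$ lies in $[-2M\Lambda,2M\Lambda]\subset(-\xi_*,\xi_*)$, and $\|q\|_{L^2}+\|q\|_{L^\infty}\les\eps$.

Let $\mathcal U(q)=q-\mathcal B(q,q)+\cdots$ be the formal inverse, truncated at degree $M$. Then $\uu=\mathcal U(q)+O_{L^2}(\eps^M)$, and
\begin{equation}\label{qeq}
\dt q_\s+i\s\omega(D)q_\s=i\sum_{j=2}^Mm_{j,\s}(q)+O_{L^2}(\eps^M).
\end{equation}
The symbols $m_{j,\s}$ are smooth, real, and odd. The quadratic term is $\dx\mathcal N^\flat_\s(q,q)$, where $\mathcal N^\flat_\s$ has symbol $(1-\vartheta(\xi_1)\vartheta(\xi_2))n_{2,\s}$. Thus
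\begin{equation}\label{m2}
m_{2,\s}(\z_1,\z_2)=0\quad\text{if }|\xi_1|,|\xi_2|\ge2\ld_0 .
\end{equation}
For $\z=(\s,\xi)$, put $\gamma(\z)=3m_{3,\s}(\z,\z,-\z)$ and $g'(\z)=\s\omega''(\xi)$.

\begin{lemma}\label{LEM:sign}
There is an absolute constant $\xi_*\in(0,1)$ such that $\gamma(\z)/g'(\z)<0$ for $2\ld_0\le|\xi|\le\xi_*$.
\end{lemma}

\begin{proof}
The cubic term in \eqref{qeq} is
\[
\dx\mathcal N_3(q)+2\mathcal B\big(q,\dx\mathcal N_2(q)\big)-2\dx\mathcal N^\flat\big(q,\mathcal B(q,q)\big).
\]
If $q_\s=2\cos\xi x$ and $q_{-\s}=0$, then $i\gamma(\z)$ is the coefficient of $e^{ix\xi}$ in its $\s$-component. Only the values $\vartheta(0)=0$ and $\vartheta(\xi)=\vartheta(2\xi)=1$ occur, so $\gamma$ does not depend on $\ld_0$.

Take $\s=+$ and let $\xi\to0$. The first term contributes $O(\xi)$. So do the interactions whose intermediate wave has sign $-$, since the relevant values of $b$ stay bounded. The remaining interactions are those of KdV. For these,
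\[
b_+=\frac{2n_0}{\xi_1\xi_2}\big(1+O(\xi^2)\big),\qquad n_0=-\tfrac34,
\]
by \eqref{n0}. To leading order, the second harmonic and the zero mode contribute, respectively,
\[
2\Big(-\frac{n_0}{\xi^2}\Big)2i\xi n_0=-\frac{4in_0^2}\xi\qquad\text{and}\qquad-2i\xi n_0\Big(-\frac{4n_0}{\xi^2}\Big)=\frac{8in_0^2}\xi .
\]
For $\s=-$, the value of $b$ is the same and that of $n_2$ changes sign. Hence $\gamma(\z)=\frac{9\s}{4\xi}+O(\xi)$, while $g'(\z)=-\s\xi+O(\xi^3)$.
\end{proof}

\subsection{Space-time bounds}

A \emph{cutoff at} $\z=(\s,\xi)$ is a real $\phi\in C_c^\infty(\R)$ with $\phi(\xi)\ne0$, independent of $\eps$ and of the solution. We then write $q_\phi=\phi(D)q_\s$. We also write $f^y=f(\cdot+y)$. For $\ld\ge3\ld_0$ and $\al\in\R$, consider the following statements.
\begin{itemize}
\item[] $\mathbf E(\ld,\al)$: $\sup_t\|P_{>\ld}q\|_{L^2}^2\les\eps^\al$.
\item[] $\mathbf T(\ld,\al)$: if $|\xi|>\ld$ and $\z'\ne\pm\z$, there are cutoffs $\phi$ at $\z$ and $\tilde\phi$ at $\z'$ such that $\sup_y\|q_\phi q_{\tilde\phi}^y\|_{L^2_{t,x}}^2\les\eps^\al$.
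\item[] $\mathbf S(\ld,\al)$: if $|\xi|>\ld$, there is a cutoff $\phi$ at $\z$ such that $\|q_\phi\|_{L^6_{t,x}}^6\les\eps^\al$.
\item[] $\mathbf D(\ld,\al)$: if $|\xi|>\ld$, there is a cutoff $\phi$ at $\z$ such that $\sup_y\|\dx(q_\phi\overline{q_\phi^y})\|_{L^2_{t,x}}^2\les\eps^\al$.
\end{itemize}
The constants may depend on the labels. Each statement remains true when $\ld$ increases or $\al$ decreases. The last three are trivial at labels with $|\xi|\ge\xi_*$. Since $q$ is real, it suffices to check them at nonnegative frequencies.

Call $(\z_1,\dots,\z_j)$ \emph{large} if $\max|\xi_i|>2M\ld$. At a large point of $\Gamma_j$ with $j\le2M$, at least two frequencies exceed $\ld$ in modulus. Put the labels with $|\xi_i|\le\ld$ in one class, and group the others into classes $\{\pm\z\}$. For $4\le j\le2M$, a large point of $\Gamma_j$ is then of exactly one of three types.
\begin{itemize}
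\item[I.] No class contains more than $j-2$ labels.
\item[II.] A class $\{\pm\z\}$ with $|\xi|>\ld$ contains exactly $j-1$ labels.
\item[III.] A class $\{\pm\z\}$ with $|\xi|>\ld$ contains all labels. Then $j$ is even, and half of the labels equal $\z$.
\end{itemize}

\begin{lemma}\label{LEM:multi}
Assume $\mathbf T(\ld,\al_1)$ and $\mathbf S(\ld,\al_2)$. Consider a $j$-linear expression in arbitrary translates of $q$, whose symbol is smooth and supported close enough to a given large point of $\Gamma_j$. Uniformly in the translations, its $L^1_{t,x}$-norm is
\[
\les\begin{cases}
\eps^{\al_1+j-4}&\text{for type I},\\
\eps^{\frac12(\al_1+\al_2)+j-5}&\text{for type II and }j\ge5,\\
\eps^{\al_2+j-6}&\text{for type III and }j\ge6.
\end{cases}
\]
If $j=6$, the symbol vanishes at all points of type III, and $\mathbf D(\ld,\al_2)$ holds, then the last bound improves to $\eps^{\al_2+1}$.
\end{lemma}

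\begin{proof}
Dividing the symbol by the relevant cutoffs, we reduce to products of translates of functions $q_\phi$. For type I there are two disjoint pairs, each made of labels from different classes. We put both pairs in $L^2$. For type II we put one such pair in $L^2$ and three factors in $L^6$. For type III we put six factors in $L^6$. Each remaining factor is $O(\eps)$ in $L^\infty$.

For the last claim, a symbol vanishing on the line $\{(\xi,\xi,\xi,-\xi,-\xi,-\xi)\}$ is locally a sum of smooth multiples of $\xi_i+\xi_l$ with $i\le3<l$. We bound the differentiated pair by $\mathbf D$, three factors by $\mathbf S$, and the last factor in $L^\infty$.
\end{proof}

We will apply this lemma on compact sets of large points, by means of a finite partition of unity.

\subsection{Almost conservation laws}

Let $\ld_1=8M^4\ld$ and assume $\ld_1\le\frac12$. Put $Z_0=\{\z:|\xi|<3\ld_0\}$. We use two kinds of densities $\rho$, each with an open set of labels $Z=-Z$.
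\begin{itemize}
\item[(H)] $\rho=\rho_2(q)$, where $\rho_2$ is real and even, vanishes unless $\s_1=\s_2$, and has compact support in $Z^2$. Here $Z\subset\{|\xi|>\ld_1\}$.
\item[(L)] $\rho$ is the part of degree at most $M$ of $\mathcal P\big(\mathcal U(\chi(D/\ld_1)q)\big)$. Here $Z=\{|\xi|<3\ld_1\}$.
\end{itemize}
For a symmetric symbol of degree $2k$, let
\[
[\rho_{2k}](\z)=\binom{2k}k\rho_{2k}(\z,\dots,\z,-\z,\dots,-\z).
\]
This is the mean value of $\rho_{2k}(q)$ when $q_\s=2\cos\xi x$ and $q_{-\s}=0$.

\begin{lemma}\label{LEM:dens}
Assume $\mathbf T(\ld,\al)$ and $\mathbf S(\ld,\al)$ with $\al\le M-N$. Let $\rho$ be of kind {\rm(H)} or {\rm(L)}. Then there are polynomials $\rho^\sharp=\rho+\rho_3'+\rho_4'$ and $J=J_2+\dots+J_M$ such that
\begin{equation}\label{law}
\|\dt\rho^\sharp+\dx J\|_{L^1_{t,x}}\les\eps^\al .
\end{equation}
They have the following properties.
\begin{itemize}
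\item[(a)] $J_2=\s_1W\rho_2$.
\item[(b)] On the support of each cubic symbol at least two labels lie in $Z\cup Z_0$. On the support of each quartic symbol at least one does.
\item[(c)] On the supports of $\rho_3'$ and $\rho_4'$ we have $|\Sigma|<\ld$, and two frequencies exceed $\ld$ in modulus. In case {\rm(H)}, all symbols are supported at large points.
\item[(d)] In case {\rm(H)}, for $\ld<|\xi|<1$,
\begin{equation}\label{flux4}
[J_4]-g[\rho_4']=-\tfrac12\gamma\,\partial_\xi[\rho_2]-\beta[\rho_2],
\end{equation}
where the function $\beta(\z)$ does not depend on $\rho$.
\end{itemize}
In case {\rm(H)}, for $\rho_2$ supported in a fixed compact set, the construction is linear and continuous in $\rho_2\in C^\infty$, and the constant in \eqref{law} involves finitely many derivatives of $\rho_2$.
\end{lemma}

\begin{proof}
By \eqref{qeq}, $\dt\rho=i\sum_{j=2}^Mr_j(q)$ up to $O(\eps^M)$ in $L^1_x$. This error is acceptable, since $T\le\eps^{-N}$. The symbols $r_j$ are real, odd, and symmetric. We always multiply them by $\prod\chi(\xi_i)$, which does not change $r_j(q)$. We have $r_2=-\Sigma\,\s_1W\rho_2$, which gives (a).

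For $j\ge3$, $r_j$ vanishes on $\Gamma_j\cap\{\max|\xi_i|\le\ld_1/M\}$. In case (H) this follows from the support of $\rho_2$. In case (L), all factors $\chi(\cdot/\ld_1)$ equal $1$ on this set, and it follows from conservation of momentum.

We extend a function on $\Gamma_j$ by composing it with the orthogonal projection onto $\Gamma_j$ and multiplying by $\chi(\Sigma/\delta_0)$, with $\delta_0$ small. This operation, denoted $\Ext$, preserves symmetry and parity and enlarges supports by at most $2\delta_0$.

\emph{Cubic terms.} A symmetric odd symbol vanishes at each point whose negative is a permutation of it. Thus $r_3$ vanishes at the points \eqref{res3}, and $r_3/\Omega$ is smooth on $\Gamma_3$. Let $\rho_3'=\Ext(r_3/\Omega)$. Adding it to $\rho$ replaces $r_3$ by $r_3-\Omega\rho_3'$, which vanishes on $\Gamma_3$. It also modifies $r_j$ for $j\ge4$; we keep the same names.

\emph{Quartic terms.} At a point of $\Gamma_4$ of type II, $|\Omega|$ equals $2|\omega(\xi)|$ or $|3\omega(\xi)\pm\omega(3\xi)|$, and so is not zero. Near a point $(\z,\z,-\z,-\z)$ of type III, the function $\Omega$ on $\Gamma_4$ equals $(\xi_1+\xi_3)(\xi_1+\xi_4)$ times an average of $g'$, which is not zero. By the parity argument, $r_4$ vanishes on $\Gamma_4$ when $\xi_1+\xi_3=0$ and when $\xi_1+\xi_4=0$. So $r_4/\Omega$ is smooth on $\Gamma_4$ near the points of types II and III.

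Let $\Theta$ be a symmetric even cutoff, supported in such a neighborhood and equal to $1$ near the points of these types with $3M\ld\le\max|\xi_i|\le2$. We add $\rho_4'=\Ext(\Theta r_4/\Omega)$ to the density.

\emph{The flux.} Each of the two corrections lowers the threshold $\ld_1/M$ by at most a factor $M$, apart from the effect of $\delta_0$. Hence the final symbols $r_j$, $j\ge3$, vanish on $\Gamma_j$ when $\max|\xi_i|\le3M\ld$. Moreover, $r_3=0$ on $\Gamma_3$, and $r_4|_{\Gamma_4}$ is supported at points of type I. For $j\ge3$, set
\[
J_j=-\big(r_j-\Ext(r_j|_{\Gamma_j})\big)/\Sigma .
\]
Up to acceptable errors, $\dt\rho^\sharp+\dx J$ then has symbols $i\Ext(r_j|_{\Gamma_j})$, $4\le j\le M$. For small $\delta_0$, Lemma \ref{LEM:multi} gives \eqref{law}.

The cubic part of $\dt\rho$ comes from the cubic part of $\rho$, or from $\rho_2$ and $m_2$. By \eqref{m2}, it has two labels in $Z\cup Z_0$. Every quartic term of $\dt\rho$ has a label in $Z$, and every quartic term of $\dt\rho_3'$ has a label in $Z_0$. This proves (b). Property (c) and the linear dependence on $\rho_2$ are clear from the construction.

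\emph{Proof of {\rm(d)}.} Near $(\z,\z,-\z,-\z)$, the correction $\rho_3'$ does not contribute to the quartic terms, by \eqref{m2}. So, in a full neighborhood of this point,
\begin{equation}\label{id4}
r_4^0-\Omega\rho_4'+\Sigma J_4=0,
\end{equation}
where $r_4^0$ is the symmetrization of $2\rho_2(\xi_1+\xi_2+\xi_3,\xi_4)\,m_3(\xi_1,\xi_2,\xi_3)$. All signs equal $\s$ and are omitted. On the curve $(\xi+\tau,\xi+\tau,-\xi+\tau,-\xi+\tau)$ we have $\Sigma=4\tau$, $\Omega=4g\tau+O(\tau^3)$, and $r_4^0=H(\tau)-H(-\tau)$, where
\[
H(\tau)=\rho_2(\xi+3\tau,-\xi+\tau)\,m_3(\xi+\tau,\xi+\tau,-\xi+\tau).
\]
Differentiating \eqref{id4} at $\tau=0$ gives $[J_4]-g[\rho_4']=-3H'(0)$. Since $\rho_2$ is symmetric and even, $\partial_1\rho_2=-\partial_2\rho_2=\frac14\partial_\xi[\rho_2]$ at $(\xi,-\xi)$. Hence
\[
3H'(0)=\tfrac12\gamma\,\partial_\xi[\rho_2]+\beta[\rho_2],\qquad\beta=\tfrac32(\partial_1+\partial_2+\partial_3)m_3(\xi,\xi,-\xi).\qedhere
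\]
\end{proof}

\subsection{Proof of Proposition \ref{PROP:mid}}

The proposition follows by iterating the next lemma.

\begin{lemma}\label{LEM:step}
There is an absolute constant $C_1$ such that the following holds with $L=C_1M^4$. Let $3\ld_0\le\ld\le L^{-3}$ and $\al+\frac12\le M-N$. If $\mathbf E,\mathbf T,\mathbf S,\mathbf D$ hold at $(\ld,\al)$, then they hold at $(L^3\ld,\al+\frac12)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:mid}]
Take $\ld_0$ so small that $3ML^{6M}\ld_0\le\ld_*$. Since $T\le\eps^{-N}$, the four statements hold trivially at $(3\ld_0,-N)$. After $2M$ applications of Lemma \ref{LEM:step}, we obtain $\mathbf E(\ld_*/M,M-N)$. As $M-N=2N+4$, this says that $\|P_{>\ld_*/M}q\|_{L^2}\les\eps^{N+2}$. Every term of $P_{>\ld_*}\mathcal U(q)$ contains such a factor, so $\|P_{>\ld_*}\uu\|_{L^2}\les\eps^{N+2}$. The frequencies above $M\Lambda$ are covered by \eqref{boot} and \eqref{Y}.
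\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:step}]
Let $\rho$ be of kind (H), and let $\tilde\rho$ be of either kind. By Lemma \ref{LEM:dens}\,(c) and $\mathbf E(\ld,\al)$, we have $\|\rho^\sharp\|_{L^1_x}\les\min(\eps^\al,\eps^2)$. Also $\|\tilde\rho^\sharp\|_{L^1_x}\les\eps^2$. Differentiating $\iint_{x>x'}\rho^\sharp(x)\tilde\rho^\sharp(x'+y)\,dx\,dx'$ in time and using \eqref{law}, we obtain, uniformly in $y$,
\begin{equation}\label{Mor}
\int_0^T\!\!\int\Big(J\,(\tilde\rho^\sharp)^y-\rho^\sharp\tilde J^y\Big)dx\,dt=O(\eps^{\al+2}).
\end{equation}
The terms on the left have degree between $4$ and $2M$ and are supported at large points. Only the values of their symbols on $\Gamma_j$ matter, so Lemma \ref{LEM:multi} applies to those of degree at least $5$.

We will use \eqref{Mor} for densities of the form
\begin{equation}\label{rhoa}
\rho=\iint e^{ix(\xi_1-\xi_2)}\,\mathsf a(\xi_1,\xi_2)\,\hat q_\s(\xi_1)\overline{\hat q_\s(\xi_2)}\,d\xi_1d\xi_2,
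\end{equation}
with $\mathsf a$ real, symmetric, and supported in $I^2$ for a short interval $I\subset(\ld_1,\xi_*)$. They are of kind (H), and $[\rho_2]=\mathsf a(\xi,\xi)$ for $\xi>0$.

Let $A(\xi_1,\xi_2;\xi_3,\xi_4)$ be real and smooth, symmetric in each pair, and compactly supported in $I^2\times\tilde I^2$. By Fourier series, $A=\sum_k\mathsf a_k\otimes\tilde{\mathsf a}_k$ with symbols as in \eqref{rhoa} and rapid convergence. We apply \eqref{Mor} to each term, with signs $\s$ and $\s'$, and sum. We call the result \eqref{Mor} \emph{with weight} $A$. Its quartic term has the symbol
\begin{equation}\label{quart}
A\cdot\big(\s W(\xi_1,-\xi_2)-\s'W(\xi_3,-\xi_4)\big)\quad\text{on}\quad\xi_1-\xi_2+\xi_3-\xi_4=0 .
\end{equation}

\smallskip\noindent
\textbf{Step 1: $\mathbf T(L\ld,\al+1)$.}
Suppose that the sets $Z$ and $\tilde Z$ of the two densities are disjoint. We claim that all terms of degree at least $5$ in \eqref{Mor} are $O(\eps^{\al+1})$. By Lemma \ref{LEM:multi}, we only have to exclude quintic points of type II and sextic points of type III. By Lemma \ref{LEM:dens}\,(b), at such a point the repeated class $\{\pm\z\}$ would meet both $Z\cup Z_0$ and $\tilde Z\cup Z_0$. This is impossible, since $|\xi|>\ld\ge3\ld_0$.

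Now let $L\ld<\xi<\xi_*$, and let $\z'\ne\z$ with $0\le\xi'<\xi_*$.

If $\xi'>\ld_1$, take narrow cutoffs $\phi,\tilde\phi$ at $\z,\z'$. Since $g(\z)\ne g(\z')$, the weight
\[
A=\frac{\phi(\xi_1)\phi(\xi_2)\tilde\phi(\xi_3)\tilde\phi(\xi_4)}{\s W(\xi_1,-\xi_2)-\s'W(\xi_3,-\xi_4)}
\]
is smooth, and $Z,\tilde Z$ can be taken disjoint. By \eqref{quart}, the quartic term is $\|q_\phi q^y_{\tilde\phi}\|_{L^2_{t,x}}^2$. It is therefore $O(\eps^{\al+1})$.

If $\xi'\le\ld_1$, take $\rho=|q_\phi|^2$ and $\tilde\rho$ of kind (L). For large $C_1$ and narrow $\phi$, the sets $Z,\tilde Z$ can be taken disjoint. Put
\[
f=c(D)^{-1/2}\chi(D/\ld_1)q,\qquad\mathcal I(y)=\sum_\pm\|q_\phi f_\pm^y\|_{L^2_{t,x}}^2 .
\]
Then $\tilde\rho_2=f_+^2-f_-^2$ and $\tilde J_2=\sum_\pm W(f_\pm,f_\pm)$. Moreover, $J_2-g(\z)|q_\phi|^2$ is a bilinear expression in $q_\phi$ and $\overline{q_\phi}$, whose kernel has $L^1$-norm $o(1)$ as the support of $\phi$ shrinks. By \eqref{W} and the Cauchy-Schwarz inequality, minus the quartic term in \eqref{Mor} is at least
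\[
\big(1-|g(\z)|\big)\mathcal I(y)-\big(4C_0\ld_1^2+o(1)\big)\sup_{y'}\mathcal I(y').
\]
By \eqref{speed}, $1-|g(\z)|\ge16C_0\ld_1^2$ if $C_1$ is large. The supremum is finite, so we conclude that $\sup_y\mathcal I(y)\les\eps^{\al+1}$. As $c^{-1/2}\chi(\cdot/\ld_1)$ is a cutoff at $\z'$, this completes Step 1.

\smallskip\noindent
\textbf{Step 2: $\mathbf S(L^2\ld,\al+\frac12)$.}
We now use Lemmas \ref{LEM:multi} and \ref{LEM:dens} with the threshold $L\ld$, so that $\al_1=\al+1$ and $\al_2=\al$. Fix a label with sign $\s$ and frequency in $(L^2\ld,\xi_*)$. Let $\phi=\phi_0^3$, where $\phi_0\ge0$ is a narrow cutoff at this label. Put $\Delta=\frac12(\xi_1+\xi_2-\xi_3-\xi_4)$, take $\s'=\s$, and let
\begin{equation}\label{A}
A=\frac{\s\Delta^2\prod_{i=1}^4\phi(\xi_i)}{W(\xi_1,-\xi_2)-W(\xi_1-\Delta,\Delta-\xi_2)} .
\end{equation}
The denominator is $\Delta$ times an average of $\omega''$. Hence $A$ is smooth, and it is symmetric in each pair. On the hyperplane in \eqref{quart} we have $\Delta=\xi_1-\xi_4=\xi_2-\xi_3$. So the quartic term is exactly
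\begin{equation}\label{pos}
\big\|\dx\big(q_\phi\overline{q_\phi^y}\big)\big\|_{L^2_{t,x}}^2 .
\end{equation}

Take $y=0$, and let $\Xi$ be the symmetrized symbol of the sextic term. We compute $[\Xi]$ by evaluating on $q_\s=2\cos\xi x$ with $\xi>L\ld$. On this function the cubic densities vanish, by Lemma \ref{LEM:dens}\,(c). The quadratic densities \eqref{rhoa} are constant, and $J_2=g\rho_2$. By \eqref{flux4}, each pair of densities contributes
\[
\big([J_4]-g[\rho_4']\big)[\tilde\rho_2]-[\rho_2]\big([\tilde J_4]-g[\tilde\rho_4']\big)
=-\tfrac12\gamma\big([\tilde\rho_2]\,\partial_\xi[\rho_2]-[\rho_2]\,\partial_\xi[\tilde\rho_2]\big).
\]
Summing over $k$, we find
\[
[\Xi](\z)=-\tfrac12\gamma(\z)\,(\partial_\xi-\partial_{\xi'})A(\xi,\xi;\xi',\xi')\Big|_{\xi'=\xi}=-\frac{\gamma(\z)}{g'(\z)}\phi(\xi)^4 .
\]
At labels of sign $-\s$, $[\Xi]$ vanishes. By Lemma \ref{LEM:sign}, the right side equals $\phi_*^6$, where $\phi_*=\phi_0^2(-\gamma/g')^{1/6}$ is a cutoff at our label.

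Thus the sextic term is $\|q_{\phi_*}\|_{L^6_{t,x}}^6$ plus a term whose symbol vanishes at all points of type III. By Lemma \ref{LEM:multi}, the latter term and the terms of higher degree are $O(\eps^{\al+1})$, and the quintic terms are $O(\eps^{\al+\frac12})$. Since \eqref{pos} is nonnegative, we obtain $\|q_{\phi_*}\|^6_{L^6_{t,x}}\les\eps^{\al+\frac12}$.

\smallskip\noindent
\textbf{Step 3: $\mathbf D(L^3\ld,\al+\frac12)$.}
Use the weight \eqref{A} with the threshold $L^2\ld$ and any $y$. By Steps 1 and 2, all terms of degree at least $5$ are $O(\eps^{\al+\frac12})$. Hence so is \eqref{pos}.

\smallskip\noindent
\textbf{Step 4: $\mathbf E(L^3\ld,\al+\frac12)$.}
Apply Lemma \ref{LEM:dens} at $(L^2\ld,\al+\frac12)$ to $\rho=\sum_\s(\phi(D)q_\s)^2$. Here $\phi\in C_c^\infty$ is even, vanishes for $|\xi|\le\frac12L^3\ld$, and equals $1$ for $L^3\ld\le|\xi|\le1$. By (c) and $\mathbf E(\ld,\al)$, the corrections $\rho_3',\rho_4'$ are $O(\eps^{\al+1})$ in $L^1_x$. By \eqref{data} and the support of $b$, we have $\int\rho(0)dx\les\eps^{2M}$. Integrating \eqref{law} gives $\int\rho(t)dx\les\eps^{\al+\frac12}$.
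\end{proof}

\section{High frequencies}\label{SEC:high}

In this section we prove Proposition \ref{PROP:high}. Assume \eqref{mid}, let $\ld_2=(N+2)\ld_*$, and redefine $\uu=P_{\le\ld_2}u$. Lemma \ref{LEM:trunc} applies with $m=N+2$. All constants below are uniform in the dyadic parameter $\nu$.

We call a function $f$ \emph{negligible} if $|f|_{s-p}\les\eps^{N+2}$, and an operator negligible if its norm on $L^2$ is $O(\eps^{N+2})$. After time derivatives are eliminated by the equation, $B$, $V$, $a^{\pm1/2}$, and $\dt\sqrt a$ are power series in $U$ with symbol bounds of the same form as for $X$. By \eqref{mid}, each of them is a polynomial in $\uu$ of degree at most $N+2$ plus a negligible function.

\subsection{Proof of Proposition \ref{PROP:high}}

Let
\[
\varphi(x)=\frac1{1+\eps^2x^2},\qquad\ee=\varphi*\big|c(D)^{-1/2}\uu\big|^2,\qquad\|w\|_\ee^2=\int\ee\,|w|^2dx.
\]
Since $\uu$ has bounded spectrum, we have, for $k\ge1$,
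\begin{equation}\label{e}
|\uu|^2\les\ee\les\eps^2,\quad\|\ee\|_{L^1}\les\eps,\quad|\dx^k\ee|\les\eps\,\ee,\quad\ee(x+y)\le2(1+\eps^2y^2)\,\ee(x).
\end{equation}
We need two estimates for the linearized equation. They are proved in the next subsection.

\begin{lemma}\label{LEM:lin}
There is $L_1=L_1(N)$ such that the following holds if $L_1\ld_*\le\min(\nu,1)$. Let $h\in C^1([0,T];H^\infty)$, $F=\dt h-X'(U)h$, and $w=\CC h$. Put
\[
\mathcal E=\eps\|w\|^2_{L^\infty_tL^2_x}+\|w\|_{L^\infty_tL^2_x}\big\|\mathbf 1_{[\nu/3,3\nu]}(|D|)\,\CC F\big\|_{L^1_tL^2_x}.
\]
Then
\begin{align}
\int_0^T\|\CC\phi_\nu(D)h\|_\ee^2\,dt&\les\eps\int_0^T\|w\|_\ee^2\,dt+\mathcal E,\label{lin1}\\
\|\CC\phi_\nu(D)h\|^2_{L^\infty_tL^2_x}&\les\|w(0)\|_{L^2}^2+\int_0^T\|w\|_\ee^2\,dt+\mathcal E.\label{lin2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:high}]
Let $\mathbf H(\ld,\al)$ be the statement
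\[
\|z^\nu\|^2_{L^\infty_tL^2_x}+\int_0^T\|z^\nu\|_\ee^2\,dt\les\eps^\al\jb\nu^{-2s-4}\qquad\text{for all }\nu\ge\ld .
\]
By \eqref{boot} and \eqref{mid}, $\mathbf H(2\ld_*,0)$ holds. We show that $\mathbf H(\ld,\al)$ implies $\mathbf H(8L_2\ld,\al+1)$ whenever $\ld\ge2\ld_*$ is dyadic and $\al\le2M+1$. Here $L_2\ge L_1$ is a large dyadic constant depending only on $N$. Iterating $2M+2$ times proves the proposition, with $\ld_*=\frac12(8L_2)^{-2M-2}\Lambda$.

Let $\nu\ge L_2\ld$. The function $\tilde\phi_\nu=\sum_{\nu/8\le\nu'\le8\nu}\phi_{\nu'}$ equals $1$ for $\nu/8\le|\xi|\le8\nu$ and vanishes for $|\xi|\le\nu/16$. We apply Lemma \ref{LEM:lin} to $h=\tilde\phi_\nu(D)U$. Then $w=\sum_{\nu/8\le\nu'\le8\nu}z^{\nu'}$ and $\CC\phi_\nu(D)h=z^\nu$.

The $j$-linear symbol of $F$ is that of $X$ multiplied by
\[
\tilde\phi_\nu(\xi_1+\dots+\xi_j)-\sum_i\tilde\phi_\nu(\xi_i).
\]
This factor vanishes unless one of the $|\xi_i|$ exceeds $\nu/(16j)$. If $\nu/4\le|\Sigma|\le4\nu$, it vanishes unless two of them do. For $j\le2M$, we bound one such input by $\mathbf H(\ld,\al)$ and \eqref{Y}, and the second by \eqref{mid}. For $j>2M$, we use only $\|U\|_{H^s}\les\eps$ and the bound $\sum_{j>2M}j^{2s}(C\eps)^j\les\eps^{N+2+\frac\al2}$. Young's inequality gives
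\[
\|F\|_{H^1}\les\eps^{\frac\al2}\jb\nu^{p-s},\qquad\big\|\mathbf 1_{[\nu/4,4\nu]}(|D|)F\big\|_{H^1}\les\eps^{N+2+\frac\al2}\jb\nu^{2p-2s}.
\]

The polynomial parts of the coefficients of $\CC$ shift frequencies by at most $(N+2)\ld_2\ll\nu$. So the part of $F$ with $|\xi|\notin[\nu/4,4\nu]$ reaches $[\nu/3,3\nu]$ only through a negligible coefficient at frequency $\gtrsim\nu$. This gives a factor $\eps^{N+2}\jb\nu^{p-s}$. Since $s\ge2p+2$, we obtain
\[
\big\|\mathbf 1_{[\nu/3,3\nu]}(|D|)\,\CC F\big\|_{L^2}\les\eps^{N+2+\frac\al2}\jb\nu^{-s-2},\qquad\mathcal E\les\eps^{\al+1}\jb\nu^{-2s-4}.
\]
Now \eqref{lin1} gives the weighted bound with exponent $\al+1$ for $\nu\ge L_2\ld$. Inserting it into \eqref{lin2} and using \eqref{data}, we get the $L^\infty_tL^2_x$ bound for $\nu\ge8L_2\ld$.
\end{proof}

\subsection{Proof of Lemma \ref{LEM:lin}}

\emph{The equation for $w$.} The derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $h_1$ is $-G(\eta)(Bh_1)-\dx(Vh_1)$; see \cite{La05,La13}. As in those references, it follows that in terms of $h_1$ and $\tilde h_2=h_2-\dx(Bh_1)$, the equation $\dt h=X'(U)h$ becomes
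\[
\dt h_1+\dx\big(Vh_1+K(\eta)\tilde h_2\big)=0,\qquad\dt\tilde h_2+\dx\big(V\tilde h_2+ah_1\big)=0 .
\]
With the source $F$, we therefore have $\dt w=\LL w+\CC F$, where
\begin{align*}
(\LL w)_\s&=-V\dx w_\s-i\s\sqrt a\,\omega(D)w_\s+(\mathcal Rw)_\s,\\
(\mathcal Rw)_\s&=\big((\dt+V\dx)\sqrt a-\sqrt a\,V_x\big)h_1-i\s[\omega(D),\sqrt a\,]\sqrt a\,h_1\\
&\quad-i\s[\omega(D),V]\tilde h_2-\sqrt a\,\dx\big(K(\eta)-c(D)^2\big)\tilde h_2 .
\end{align*}
Here $h_1=(w_++w_-)/(2\sqrt a)$ and $\tilde h_2=\frac12c(D)^{-1}(w_+-w_-)$.

\smallskip
\emph{Operator classes.} Let $\Op^r_d$ consist of finite sums of operators
\[
w\mapsto\int e^{ix(\xi+\Sigma)}m(\z_1,\dots,\z_j;\xi)\,\hat{\uu}(\z_1)\cdots\hat{\uu}(\z_j)\,\hat w(\xi)\,d\z\,d\xi,\qquad j\ge d,
\]
where the matrix $m$ is smooth and satisfies $|\partial_\z^k\partial_\xi^lm|\les\jb\xi^{r-l}$ for bounded $\z$. Since $\uu$ has bounded spectrum, these classes are stable under adjoints, the indices add under composition, and commutators of scalar operators gain one order.

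By \eqref{e}, an element of $\Op_1^r$ is a pseudodifferential operator whose symbol is $O(\eps)$ in $S^r_{1,0}$. An element of $\Op_2^r$ is $\ee$ times an operator whose symbol is $O(1)$ in $S^r_{1,0}$. Operators of order $0$ are bounded for $\|\cdot\|_\ee$, because their kernels decay rapidly off the diagonal and $\ee$ satisfies the last bound in \eqref{e}. Hence
\begin{equation}\label{wt}
\|\mathcal Aw\|_\ee\les\eps\|w\|_\ee\quad(\mathcal A\in\Op_1^0),\qquad|\jb{\mathcal Aw,w}|\les\|w\|_\ee^2\quad(\mathcal A\in\Op_2^0).
\end{equation}
Likewise, a multiplier $m(D)$ of order $0$ commutes with $\ee^{1/2}$ up to a relative error $O(\eps)$. So its norm for $\|\cdot\|_\ee$ is at most $\sup|m|+O(\eps)$.

In the rest of the proof, membership in these classes is understood modulo negligible operators. By Lemma \ref{LEM:K}, $\mathcal R\in\Op_1^0$. Moreover, $\CC\phi_\nu(D)h-\phi_\nu(D)w$ is an element of $\Op_1^0$ applied to $w$. It therefore suffices to prove \eqref{lin1} and \eqref{lin2} with $\phi_\nu(D)w$ on the left.

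\smallskip
\emph{Proof of \eqref{lin2}.} For a time-dependent operator $S$, put $\mathfrak DS=\dt S+S\LL+\LL^*S$, so that
\begin{equation}\label{dS}
\frac d{dt}\jb{Sw,w}=\jb{\mathfrak DS\,w,w}+\jb{S\CC F,w}+\jb{w,S^*\CC F}.
\end{equation}
The terms of positive order in $\LL$ are diagonal and have imaginary symbols. Hence $\mathfrak D(\phi_\nu(D)^2)\in\Op_1^0$.

Consider the part of this operator that is linear in $\uu$, and let $(\s'',\theta)$ be the label of $\uu$. Its diagonal entries vanish at $\theta=0$. Indeed, at $\theta=0$ the first three terms of $\mathcal R$ do not contribute, and the other entries of $\LL$ are imaginary multipliers.

If $S_1$ is linear in $\uu$, then the linear part of $\mathfrak DS_1$ is obtained by multiplying the $(\s,\s')$ entry of its symbol by
\[
-i\big(\s''\omega(\theta)+\s'\omega(\xi)-\s\omega(\xi+\theta)\big).
\]
We may restrict to $|\theta|\le2\ld_2$ and $|\xi|\ge10\ld_2$. For $\s\ne\s'$, this factor is elliptic of order $\frac12$. For $\s=\s'$, it equals $-i\theta$ times
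\[
\s''c(\theta)-\s\int_0^1\omega'(\xi+\tau\theta)\,d\tau,
\]
which is elliptic of order $0$, because $c(\theta)\ge\omega'(2\ld_2)>\omega'(8\ld_2)$. By division we find $S_1\in\Op_1^0$, with off-diagonal entries of order $-\frac12$, such that $\mathfrak DS$ has no linear part for $S=\phi_\nu(D)^2+S_1$.

No derivative is lost in the other terms of $\mathfrak DS_1$. The scalar operator $V\dx$ enters through a commutator, up to terms of order $0$. The operator $\sqrt a\,\omega(D)$ enters through a commutator with the diagonal entries of $S_1$, and through products with the off-diagonal ones. This applies equally to the negligible parts of $V$ and $\sqrt a$. Thus
\begin{equation}\label{DS}
\mathfrak DS\in\Op_2^0 .
\end{equation}
If $L_1$ is large, then $S$ and $S^*$ see only frequencies with $|\xi|\in[\nu/3,3\nu]$. Negligible operators contribute $O(\eps^2)\|w\|^2_{L^\infty_tL^2_x}$ after integration in time. Now \eqref{lin2} follows from \eqref{dS}, \eqref{DS}, and \eqref{wt}.

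\smallskip
\emph{Proof of \eqref{lin1}.} By \eqref{mom} and Lemma \ref{LEM:trunc},
\[
\dt\mathcal P(\uu)+\dx J=O_{L^1}(\eps^{N+3}),
\]
where $J$ is a polynomial in $\uu$. Its quadratic part is $\sum_\s W(f_\s,f_\s)$, with $f=c(D)^{-1/2}\uu$. Define
\[
\Psi(t,x)=\int_{-\infty}^x\varphi*\mathcal P(\uu)\,dx'.
\]
By \eqref{e} and \eqref{W},
\begin{equation}\label{Psi}
\begin{gathered}
|\Psi|\les\eps,\qquad|\Psi_x|\le\ee,\qquad\Psi_t=-\varphi*J+O_{L^\infty}(\eps^{N+2}),\\
|\varphi*J-\ee|\le\big(2C_0\ld_2^2+O(\eps)\big)\ee .
\end{gathered}
\end{equation}
All spatial derivatives of $\Psi_x$ and of $\varphi*J$ are $O(\eps\,\ee)$.

We apply \eqref{dS} to $\Psi S$, using
\[
\mathfrak D(\Psi S)=\Psi\,\mathfrak DS+\big(\Psi_t+[\LL^*,\Psi]\big)S .
\]
By \eqref{DS}, the first term contributes $O(\eps)\|w\|_\ee^2$. Next, write $\Psi(x')-\Psi(x)$ as $x'-x$ times an average of $\Psi_x$. This shows that $[\LL^*,\Psi]$ is the diagonal operator $\s\Psi_x\omega'(D)$, plus $\ee$ times an operator with symbol $O(\eps)$ in $S^0_{1,0}$, plus a negligible operator. Dropping $S_1$ and moving one factor $\phi_\nu(D)$ to the other side also costs $O(\eps)\|w\|_\ee^2$. On the spectrum of $\phi_\nu(D)w$, the symbol $\omega'$ agrees with a symbol of order $0$ bounded by $\omega'(\nu/4)$. Using \eqref{Psi}, we obtain
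\begin{align*}
\operatorname{Re}\jb{\mathfrak D(\Psi S)w,w}\le{}&-\big(1-\omega'(\nu/4)-2C_0\ld_2^2\big)\|\phi_\nu(D)w\|_\ee^2\\
&+O(\eps)\|w\|_\ee^2+O(\eps^{N+2})\|w\|_{L^2}^2 .
\end{align*}
By \eqref{speed}, the coefficient in parentheses is at least $C_0\ld_2^2$ if $L_1$ is large.

Finally, $\Psi$ has spectrum in $[-2\ld_2,2\ld_2]$, so the source terms in \eqref{dS} again involve only $|\xi|\in[\nu/3,3\nu]$. Since $|\jb{\Psi Sw,w}|\les\eps\|w\|_{L^2}^2$, integration over $[0,T]$ gives \eqref{lin1}. This proves Lemma \ref{LEM:lin} and completes the proof of Theorem \ref{THM}. \qed

\begin{thebibliography}{99}

\bibitem{ABZ} T.~Alazard, N.~Burq, C.~Zuily, {\it On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014).

\bibitem{AD} T.~Alazard, J.-M.~Delort, {\it Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

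\bibitem{AIT} T.~Alazard, M.~Ifrim, D.~Tataru, {\it A Morawetz inequality for water waves}, Amer. J. Math. 144 (2022).

\bibitem{Al} S.~Alinhac, {\it The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).

\bibitem{AL} B.~Alvarez-Samaniego, D.~Lannes, {\it Large time existence for 3D water-waves and asymptotics}, Invent. Math. 171 (2008).

\bibitem{Ba} D.~Bambusi, {\it Hamiltonian studies on counter-propagating water waves}, arXiv:1910.04423.

\bibitem{Be} T.B.~Benjamin, {\it Instability of periodic w(sp)avetrains in nonlinear dispersive systems}, Proc. Roy. Soc. London Ser. A 299 (1967).

\bibitem{BCL} J.L.~Bona, T.~Colin, D.~Lannes, {\it Long wave approximations for water waves}, Arch. Ration. Mech. Anal. 178 (2005).

\bibitem{CFLOP} A.~Chapouto, J.~Forlano, G.~Li, T.~Oh, D.~Pilod, {\it Intermediate long wave equation in negative Sobolev spaces}, Proc. Amer. Math. Soc. Ser. B 11 (2024).

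\bibitem{Cr} W.~Craig, {\it An existence theory for water waves and the Boussinesq and Korteweg-de Vries scaling limits}, Comm. Partial Differential Equations 10 (1985).

\bibitem{CS} W.~Craig, C.~Sulem, {\it Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).

\bibitem{FM} T.~Fradin, B.~Melinand, {\it Large-time existence for the gravity water waves equations}, arXiv:2611.32994.

\bibitem{GP} M.~Gallone, A.~Ponno, {\it Hamiltonian field theory close to the wave equation: from Fermi-Pasta-Ulam to water waves}, arXiv:2202.13454.

\bibitem{HIT} B.~Harrop-Griffiths, M.~Ifrim, D.~Tataru, {\it Finite depth gravity water waves in holomorphic coordinates}, Ann. PDE 3 (2017), arXiv:1607.02409.

\bibitem{HJ} Y.~Hong, J.~Jang, {\it Long-time validity of the Korteweg-de Vries approximation for the Boussinesq equation}, arXiv:2609.30786.

\bibitem{IT1} M.~Ifrim, D.~Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023).

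\bibitem{IT4} M.~Ifrim, D.~Tataru, {\it Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations}, preprint (2024).

\bibitem{IP} A.~Ionescu, F.~Pusateri, {\it Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).

\bibitem{KV} R.~Killip, M.~Vi\c{s}an, {\it KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).

\bibitem{La05} D.~Lannes, {\it Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).

\bibitem{La13} D.~Lannes, {\it The water waves problem: mathematical analysis and asymptotics}, Math. Surveys Monogr. 188, Amer. Math. Soc., 2013.

\bibitem{PSTT} D.~Pilod, S.~Selberg, N.S.~Taki, A.~Tesfahun, {\it Improved existence time for the Whitham equation and a Whitham-Boussinesq system}, arXiv:2508.08809.

\bibitem{PV} F.~Planchon, L.~Vega, {\it Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

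\bibitem{SW} G.~Schneider, C.E.~Wayne, {\it The long-wave limit for the water wave problem. I. The case of zero surface tension}, Comm. Pure Appl. Math. 53 (2000).

\bibitem{Wa} X.~Wang, {\it Global solution for the 3D gravity water waves system above a flat bottom}, Adv. Math. 346 (2019).

\bibitem{Wh} G.B.~Whitham, {\it Non-linear dispersion of water waves}, J. Fluid Mech. 27 (1967).

\bibitem{Wu} S.~Wu, {\it Almost global wellposedness of the 2-D full water wave problem}, Invent. Math. 177 (2009).

\end{thebibliography}
\end{document}
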